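\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{framed}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\LOCAL}{\mathsf{LOCAL}}
\newcommand{\DetLOCAL}{\mathsf{DetLOCAL}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\up}{\operatorname{up}}
\newcommand{\lft}{\operatorname{left}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\msg}{\mathsf{msg}}
\newcommand{\out}{\mathsf{out}}
\newcommand{\bnd}{\mathsf{bnd}}
\newcommand{\tie}{\mathsf{tie}}
\newcommand{\err}{\mathsf{err}}
\newcommand{\cmp}{\mathsf{cmp}}
\newcommand{\cnt}{\mathsf{cnt}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}

\title{A Tight Gap Below Linear Time in the $\LOCAL$ Model}
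\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The deterministic complexities of locally checkable labeling (LCL) problems on bounded-degree graphs are known to have two gaps, both below $\log n$. Above $\log n$, a series of constructions has filled one region after another, and the landscape is usually described as dense all the way up to $\Theta(n)$. We show that there is a third gap, at the very top, and we determine exactly where it begins.
\begin{description}
\item[Sublinear time means $O(n/\log\log n)$ time.] Every LCL that can be solved in $o(n)$ rounds on bounded-degree graphs can be solved in $O(n/\log\log n)$ rounds. The same is true on bounded-degree planar graphs.
\item[Global problems are global in stronger models too.] The faster algorithm is deterministic, even if the given one uses shared randomness or quantum entanglement and succeeds only with a small constant probability. Hence a deterministic $\omega(n/\log\log n)$ lower bound implies an $\Omega(n)$ lower bound in all of these models.
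\item[The gap cannot be widened.] We construct an LCL of complexity $(1\pm o(1))\,n/\log\log n$, and for every integer $k\ge1$ an LCL of complexity $\Theta(n/\log^{1/k}n)$.
\end{description}
\end{abstract}

\section{Introduction}\label{sect:intro}

A basic question about any model of computation is whether more time allows more problems to be solved. In Linial's $\LOCAL$ model~\cite{Linial92} the answer depends on how much time one starts with. There are ranges of running times that contain the complexity of no locally checkable problem, and an algorithm whose running time falls in such a \emph{gap} can be made faster without looking at how it works. Balliu, Brandt, Olivetti, and Suomela~\cite{BBOS21} name the identification of all gaps as the ultimate goal of this line of research. In this paper we settle the part of that problem that concerns nearly linear time.

In the $\LOCAL$ model the $n$-vertex input graph is also the communication network. Vertices know $n$ and exchange messages of any size with their neighbors in synchronous rounds. Only rounds are counted. We study the \emph{locally checkable labeling} (LCL) problems of Naor and Stockmeyer~\cite{NaorS95}, in which the degrees and the label sets are bounded by constants and a solution can be verified by inspecting neighborhoods of constant radius. We compare a weak and a very strong version of the model.
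\begin{description}
\item[$\DetLOCAL$:] Vertices have distinct $O(\log n)$-bit IDs and run a deterministic algorithm.
\item[Non-signaling:] The output may be drawn from any distribution, provided that the joint distribution of the labels on each vertex set depends only on the input near that set~\cite{GavoilleKM09,ArfaouiF14}. This covers private randomness, shared randomness, and quantum communication with prior entanglement; see~\cite{Akbari25}.
\end{description}

\begin{table}[h!]
\centering
\begin{tabular}{|l|l|l|}
\multicolumn{1}{l}{\bf Range} & \multicolumn{1}{l}{\bf Complexities} & \multicolumn{1}{l}{\bf Citation}\\\hline
$\omega(1)$ to $o(\log\log^* n)$ & none & \cite{NaorS95,ChangP19}\\
$\Omega(\log\log^* n)$ to $O(\log^* n)$ & infinitely many & \cite{BHKLOS18}\\
$\omega(\log^* n)$ to $o(\log n)$ & none & \cite{ChangKP19}\\
$\Omega(\log n)$ to $O(n/\log n)$ & infinitely many & \cite{ChangP19,BHKLOS18,BBOS21}\\\hline
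$\omega(n/\log n)$ to $O(n/\log\log n)$ & infinitely many & Theorems~\ref{thm:tight} and~\ref{thm:family}\\
$\omega(n/\log\log n)$ to $o(n)$ & none & Theorem~\ref{thm:gap}\\\hline
\end{tabular}
\caption{\label{table:landscape}Deterministic complexities of LCLs on general bounded-degree graphs.}
\end{table}

\paragraph{Gap Theorems.}
Table~\ref{table:landscape} shows the two gaps previously known for general graphs. Trees have many more. Chang and Pettie~\cite{ChangP19} proved a gap between $\omega(\log n)$ and $n^{o(1)}$ on trees, Balliu et al.~\cite{BBOS21} proved one between $\omega(\sqrt n)$ and $o(n)$, and Chang~\cite{Chang20} proved one between $\omega(n^{1/(k+1)})$ and $o(n^{1/k})$ for every $k$. Some of the results for trees have since been carried over to stronger models~\cite{Dhar24,dAmoreL26}. The three gaps above are proved by \emph{pumping}. A long path in a tree meets the rest of the tree only at its two ends, so it has one of a constant number of types and can be lengthened without changing its type. A general graph need not have any such path, and the trees' gaps are known to fail there.

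\paragraph{Almost Global Problems.}
The work closest to ours is~\cite{BBOS21}. It shows that on general graphs there are infinitely many complexities between $\sqrt n$ and $n$, among them $\Theta(n^\alpha)$ for every rational $\alpha\in(1/2,1)$. The problems ask for the execution of a linear bounded automaton to be written on a grid, and the complexity is the length of the time axis. Such an automaton halts, if at all, within exponentially many steps, so this method stops at $O(n/\log n)$. To our knowledge, no LCL was known with a complexity between $\omega(n/\log n)$ and $o(n)$, and no complexity in that range had been excluded. It was conceivable, for instance, that some LCL takes $\Theta(n/\log^* n)$ rounds, or that some LCL takes $\Theta(n)$ rounds deterministically and $o(n)$ rounds with shared randomness. Lower in the landscape, shared randomness does help: it reduces the complexity of one LCL from $\Omega(\sqrt n)$ to $O(\log n)$~\cite{Shared25}.

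\subsection{New Results}

\begin{description}
\item[A gap below linear time.]
Every LCL of complexity $o(n)$ has complexity $O(n/\log\log n)$ (Theorem~\ref{thm:gap}). We first show that \emph{every} graph can be cut into pieces of weak diameter $O(n/w)$ along disjoint strips of polynomial length and average width at most $w$. The strips are found in $O(n/w)$ rounds; we cannot afford even a $\log^* n$ factor for symmetry breaking. We then pump the strips, adapting the type argument of~\cite{ChangP19} and its use on a given input graph in~\cite{BBOS21}. A cross-section of width $O(w)$ has $2^{2^{O(w)}}$ possible types, which lets us take $w=\Theta(\log\log n)$. A count of the same shape lies behind the classical $\log\log n$ threshold for space-bounded Turing machines~\cite{StearnsHL65}. The gap also holds on planar graphs, and on every minor-closed class that is closed under disjoint union (Theorem~\ref{thm:minor}). The landscape of minor-closed classes was first studied by Chang~\cite{Chang24}.

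\item[Deterministic lower bounds imply non-signaling lower bounds.]
The speedup needs only a non-signaling strategy of locality $o(n)$ with constant success probability. We run the strategy on one enormous graph that contains many pumped copies of every $n$-vertex instance, and we extract a deterministic rule by a plurality vote. The union bound over all $n$-vertex instances at a much larger size parameter, followed by an exhaustive search for the rule, is the derandomization technique of Chang, Kopelowitz, and Pettie~\cite{ChangKP19}. The vote replaces their assumption that the error probability is tiny.

\item[Problems at the edge of the gap.]
We give an LCL of complexity $(1\pm o(1))\,n/\log\log n$ (Theorem~\ref{thm:tight}), so $\Theta(n/\log\log n)$ is the largest sublinear complexity that an LCL can have. The problem asks for a bit to be copied along a path unless a flaw in the input is exhibited, a device used in~\cite{BBCORS19}. Flaws in the grid structure are certified by pointer chains, as in~\cite{BBOS21}. What is new is a family of grids of height $h$ that can remain flawless for about $2^{2^h}$ columns, and no longer. The hard instances are planar, so Theorem~\ref{thm:minor} is tight for planar graphs. A variant of the problem has complexity $\Theta(n/\log^{1/k}n)$ (Theorem~\ref{thm:family}).
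\end{description}

\section{Preliminaries}\label{sect:prelim}

\paragraph{Graph Notation.}
Graphs are finite and simple, have maximum degree at most a constant $\Delta$, and need not be connected (see Remark~\ref{rem:connected}). We write $N^t(X)$ for the set of vertices at distance at most $t$ from $X$. The \emph{weak diameter} of a vertex set is the largest distance between two of its members, measured in the whole graph. Logarithms are to base 2.

\paragraph{Locally Checkable Labeling.}
An \emph{instance} is a graph whose vertices and edges carry input labels from a fixed finite set. The input may also give each edge a direction, which does not restrict communication. The vertices of an $n$-vertex instance have distinct IDs in $\{1,\ldots,n^c\}$, for a fixed integer $c\ge1$. An LCL $\cP$ consists of a radius $r\ge1$, a finite set $\Sigma$ of output labels, and a set of acceptable rooted labeled graphs. A labeling of the vertices by $\Sigma$ \emph{satisfies} $v$ if the subgraph induced by $N^r(v)$, rooted at $v$ and taken with its inputs and outputs but without its IDs, is acceptable. A \emph{solution} satisfies every vertex. Hidden constants may depend on $\cP$, $\Delta$, and $c$.

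\paragraph{Non-signaling Strategies.}
A \emph{strategy} for size $N$ assigns to each $N$-vertex instance a probability distribution on its labelings. It has \emph{locality} $T$ if, for every set $X$ of IDs, the joint distribution of the labels on $X$ is the same in any two instances in which $N^T(X)$ induces the same subgraph, with the same IDs and inputs. It has \emph{success probability} $p$ if on every instance it produces a solution with probability at least $p$. A $T$-round algorithm in any of the models mentioned above yields a strategy of locality $T+1$.

We call $\cP$ \emph{sublinear} if there is a constant $p>0$ such that, for every $\epsilon>0$, there are arbitrarily large $N$ admitting a strategy of locality at most $\epsilon N$ and success probability $p$. In particular, every LCL with an $o(n)$-round algorithm is sublinear.

\paragraph{Ruling Sets.}
We need one classical algorithm.

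\begin{lemma}[\cite{AwerbuchGLP89}]\label{lem:ruling}
For every integer $\alpha\ge1$, there is an $O(\alpha\log n)$-round $\DetLOCAL$ algorithm that finds a set $Z$ of vertices at pairwise distance at least $\alpha$ such that every vertex is within distance $O(\alpha\log n)$ of $Z$.
\end{lemma}

\section{Cutting a Graph Along Thin Strips}\label{sect:strips}

A \emph{strip} in $G$ is a sequence $S=(L_0,\ldots,L_k)$ of disjoint, possibly empty vertex sets, called \emph{layers}, with two properties:
\begin{enumerate}
\item every edge between two vertices of $S$ joins equal or consecutive layers;
\item only vertices of $L_0$ and $L_k$ have neighbors outside $S$.
\end{enumerate}
Any run of consecutive layers of a strip is again a strip. We regard a strip as an induced subgraph together with its layers, inputs, and IDs, so the same strip can occur in different instances.

\begin{lemma}\label{lem:strips}
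Let $n$ be sufficiently large, $1\le w\le\log n$, and $\ell=\lceil n^{1/10}\rceil$. There is an $O(n/w)$-round $\DetLOCAL$ algorithm that computes, in any $n$-vertex instance $G$, a family $\cS(G)$ of pairwise disjoint nonempty strips such that:
\begin{enumerate}
\item each strip has $\ell$ layers and at most $w\ell$ vertices, and is known to all its vertices;
\item if any one layer is deleted from each strip, every component of the remaining graph has weak diameter $O(n/w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We surround each of a small number of centers by a wide annulus, with no coordination between the centers. The annuli are so small in total that their overlaps can be resolved by gathering them.

\paragraph{Phase 1.}
Apply Lemma~\ref{lem:ruling} with $\alpha=\lceil n^{9/10}\rceil$, and call the vertices of $Z$ \emph{centers}. This takes $o(n/w)$ rounds, and every vertex is within distance $D=\lceil n/w\rceil$ of a center. Each component of $G$ has at most $2n^{1/10}$ centers. Indeed, if it has more than one, then the balls of radius $\lfloor(\alpha-1)/2\rfloor$ around them are disjoint and have at least $\alpha/2$ vertices each.

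\paragraph{Phase 2.}
Let $q=\lceil n^{1/2}\rceil$ and $g=\lceil 4n/(wq\ell)\rceil$. Each center $z$ examines the $g$ disjoint annuli
\[
\{v \;:\; D+(j-1)q\ell<\dist(z,v)\le D+jq\ell\},\qquad j=1,\ldots,g,
\]
and lets $A_z$ be one with the fewest vertices. Then $|A_z|\le n/g\le wq\ell/4$. The vertices of $A_z$ are told the ID of $z$ and their layer in $A_z$, according to their distance from $z$. All of this happens within distance $D'=D+gq\ell=O(n/w)$ of $z$.

\paragraph{Phase 3.}
Let $C$ be a component of the subgraph induced by $\bigcup_z A_z$. It lies in one component of $G$, so $|C|\le 2n^{1/10}\cdot wq\ell/4=O(n^{7/10}\log n)$. Its vertices can therefore learn all of $C$ in $o(n/w)$ rounds.

For each center $z$ with $A_z\cap C\ne\emptyset$, the set $A_z\cap C$ is a strip with $q\ell$ layers: a neighbor of a vertex in an inner layer lies in $A_z$, and hence in $C$. Split it into $q$ \emph{candidates} of $\ell$ consecutive layers each. At most $q/4$ of them have more than $w\ell$ vertices. Go through these centers in order of ID, and select for each its first candidate that has at most $w\ell$ vertices and is disjoint from the candidates already selected in $C$. Such a candidate exists, because the earlier selections contain at most $2n^{1/10}w\ell<q/2$ vertices, and each of these vertices rules out at most one candidate. Let $\cS(G)$ consist of the nonempty selected candidates, over all $C$. The first property holds.

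\paragraph{Separation.}
Let $v$ be a vertex and $z$ a center with $\dist(z,v)\le D$. Any path from $v$ to a vertex outside $N^{D'}(z)$ has a subpath inside $A_z$ that runs from the first layer of $A_z$ to the last. This subpath lies in a single component $C$, and so it meets every layer of the candidate selected for $z$ in $C$. That candidate is then in $\cS(G)$, and the path meets its deleted layer. Thus the component of $v$ in the remaining graph is contained in $N^{D'}(z)$.
\end{proof}

\section{The Gap Below Linear Time}\label{sect:gap}

In this section we prove the main theorem.

\begin{theorem}\label{thm:gap}
Every sublinear LCL can be solved in $O(n/\log\log n)$ rounds in $\DetLOCAL$.
\end{theorem}

Fix a sublinear LCL $\cP$ with radius $r$ and output labels $\Sigma$. Every instance has a solution, since we can pad it with isolated vertices and apply a strategy. We may therefore assume that $n$ is sufficiently large. We use Lemma~\ref{lem:strips} with
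\[
w=\lfloor\gamma\log\log n\rfloor,
\]
where $\gamma>0$ is a small constant chosen in Lemma~\ref{lem:types}. The plan is to fix the labels on a few layers of each strip, looking at nothing but that strip, in such a way that the rest of the graph can still be labeled.

\subsection{Pumping a strip}

Let $S=(L_0,\ldots,L_k)$ be a strip. For $0\le t\le k-2r$, the \emph{window} $W_t$ is the strip $(L_t,\ldots,L_{t+2r})$, and $L_{t+r}$ is its \emph{central layer}. A path of length at most $r$ that starts in the central layer cannot leave the window. This has two consequences.
\begin{itemize}
\item[(W1)] If $v$ is in the central layer of $W_t$, then $N^r(v)\subseteq W_t$, and the labeled window determines whether $v$ is satisfied.
\item[(W2)] If a vertex $v$ of the graph is in no central layer of $S$, then $N^r(v)$ meets $S$ only in its first and last windows.
\end{itemize}
A labeling of a strip is \emph{legal} if it satisfies the vertices in all central layers. For $s\le t$, let $S[s,t]=(L_s,\ldots,L_{t+2r})$. Let $R(s,t)$ be the set of pairs, consisting of a labeling of $W_s$ and a labeling of $W_t$, that extend to a legal labeling of $S[s,t]$. For $s\le t\le u$, the strips $S[s,t]$ and $S[t,u]$ intersect exactly in $W_t$, and every window of $S[s,u]$ is a window of one of them. Hence, as a composition of relations,
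\begin{equation}\label{eq:compose}
R(s,t)\,R(t,u)=R(s,u).
\end{equation}

\begin{lemma}\label{lem:types}
If $\gamma$ is small enough, every strip with $\ell$ layers and at most $w\ell$ vertices has pairwise disjoint windows $W_a,W_i,W_j,W_b$, with $a<i<j<b$, and an isomorphism $W_i\to W_j$ preserving layers and inputs, such that
\[
R(a,i)=R(a,j)\qquad\text{and}\qquad R(i,b)=R(j,b).
\]
Here the labelings of $W_i$ and $W_j$ are identified through the isomorphism.
\end{lemma}

\begin{proof}
Consider the disjoint windows $W_0,W_{2r+1},W_{2(2r+1)},\ldots$. There are at least $\ell/(4r)$ of them. Call one \emph{small} if it has at most $8rw$ vertices. At most $\ell/(8r)$ are not small, so at least $\ell/(8r)$ are small. Let $W_a$ and $W_b$ be the first and last small ones.

For each small $W_t$ with $a<t<b$, rename its vertices $1,\ldots,|W_t|$ in order of ID. The \emph{type} of $t$ consists of the resulting graph, with its $2r+1$ layers and its inputs, and of the relations $R(a,t)$ and $R(t,b)$. There are $2^{O(w^2)}$ such graphs. Given the graph, each relation is a subset of a fixed set of at most $|\Sigma|^{16rw}$ pairs. The number of types is thus $2^{2^{O(w)}}$, which for small enough $\gamma$ is at most $2^{\sqrt{\log n}}<\ell/(8r)-2$. Two indices $i<j$ have the same type, as required.
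\end{proof}

For each such strip $S$, fix $a,i,j,b$ and the isomorphism by a rule that depends only on $S$. We call $W_i$ the \emph{gate} of $S$. For $m\ge1$, the \emph{pumped strip} $S^{(m)}$ is built from the pieces
\[
S[a,i],\quad\underbrace{S[i,j],\;\ldots,\;S[i,j]}_{2m\text{ copies}},\quad S[j,b]
\]
by identifying the last window of each piece with the first window of the next. Between two copies of $S[i,j]$ this is done through the isomorphism. The \emph{middle} of $S^{(m)}$ is the window shared by the $m$th and $(m+1)$st copies. It is a copy of the gate. Every window of $S^{(m)}$ is a window of one of the pieces, with the same induced subgraph.

Let $G^{(m)}$ be obtained from $G$ by replacing $S[a,b]$ with $S^{(m)}$ for every $S\in\cS(G)$. The windows $W_a$ and $W_b$ keep their edges to the outside. The graph $G^{(m)}$ has maximum degree at most $\Delta$ and at most $2mn$ vertices. We assign its IDs later.

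\begin{lemma}\label{lem:unpump}
Suppose $G^{(m)}$ has a solution that gives the middle of $S^{(m)}$ the labeling $\mu_S$, for each $S\in\cS(G)$. Then $G$ has a solution that gives the gate of $S$ the labeling $\mu_S$, for each $S\in\cS(G)$.
\end{lemma}

\begin{proof}
We undo the replacements one at a time, maintaining a solution. Let $\phi$ and $\psi$ be the labelings of the first and last windows of $S^{(m)}$. By~\eqref{eq:compose} and Lemma~\ref{lem:types},
\[
R(a,i)\,R(i,j)=R(a,j)=R(a,i)\qquad\text{and}\qquad R(i,j)\,R(j,b)=R(i,b)=R(j,b).
\]
The solution is legal on every piece, and therefore
\[
(\phi,\mu_S)\in R(a,i)\,R(i,j)^m=R(a,i)\qquad\text{and}\qquad(\mu_S,\psi)\in R(i,j)^m\,R(j,b)=R(i,b).
\]
So $S[a,b]$ has a legal labeling that agrees with $\phi$, $\mu_S$, and $\psi$ on $W_a$, $W_i$, and $W_b$. Put $S[a,b]$ back with this labeling. The vertices in its central layers are satisfied by (W1). By (W2), every other vertex has the same labeled $r$-neighborhood as before. The other strips and their labels are unchanged, because the strips are disjoint.
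\end{proof}

\subsection{A table of labels for the gates}

Let $\cI$ be the finite set of all $n$-vertex instances, and let $\cT=\bigcup_{G\in\cI}\cS(G)$. A \emph{table} $\lambda$ assigns to each $S\in\cT$ a labeling $\lambda(S)$ of its gate. The table is \emph{good} if every $G\in\cI$ has a solution that agrees with $\lambda(S)$ on the gate of every $S\in\cS(G)$.

\begin{lemma}\label{lem:table}
A good table exists.
\end{lemma}

\begin{proof}
Let $p$ be the constant in the definition of a sublinear LCL, and let $\delta=|\Sigma|^{-n}$. Choose $M$ so large that
\begin{equation}\label{eq:M}
|\cI|\cdot\bigl(1-(\delta/2)^n\bigr)^{\lfloor\delta M/2\rfloor}<p.
\end{equation}
Now $n$, $M$, and $|\cI|$ are fixed. Since $\cP$ is sublinear, there is a size $N$ and a strategy for that size with success probability $p$ whose locality $T$ satisfies $2(T+1)\,nM|\cI|\le N$. Set $m=T+1$. Let $H$ be the disjoint union of $M$ copies of $G^{(m)}$ for every $G\in\cI$, padded with isolated vertices to exactly $N$ vertices.

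We give $H$ random IDs from $\{1,\ldots,N\}$. For $S\in\cT$, let $M_S\ge M$ be the number of copies of $S^{(m)}$ inserted in building $H$. Reserve $M_S$ \emph{namings} for $S$, where a naming is an injective assignment of IDs to the vertices of $S^{(m)}$. All namings, over all $S$, use disjoint sets of IDs. Distribute the namings for $S$ among the copies of $S^{(m)}$ by a uniformly random bijection $\pi_S$, independently for different $S$. The remaining vertices get the remaining IDs in a fixed way. Run the strategy on the resulting instance.

Let $X$ be the set of IDs that the namings give to middles. This set does not depend on $\pi=(\pi_S)_{S\in\cT}$. Each middle is more than $T$ layers away from both ends of its pumped strip. Hence $N^T(X)$ contains only vertices of inner layers of pumped strips, and the subgraph it induces, with its IDs and inputs, does not depend on $\pi$ either. It follows that the output on $X$, viewed as a function $Y\colon X\to\Sigma$, is \emph{independent} of $\pi$.

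Through $Y$, each naming for $S$ determines a labeling of the gate of $S$. Let $\lambda_Y(S)$ be a most frequent one, and call the namings that yield it \emph{popular}. A gate has at most $1/\delta$ labelings, so at least $\delta M_S$ namings for $S$ are popular. Call a copy of $G^{(m)}$ \emph{faithful} if all its pumped strips receive popular namings.

Condition on $Y$, which leaves the $\pi_S$ uniform and independent. Fix $G\in\cI$ and reveal the namings in its first $\lfloor\delta M/2\rfloor$ copies, one copy at a time. The family $\cS(G)$ consists of at most $n$ distinct members of $\cT$. For each of them, at every step, at least $\delta M_S-\delta M/2\ge\delta M_S/2$ popular namings are still unrevealed. So each of these copies is faithful with probability at least $(\delta/2)^n$, whatever happened to the earlier ones. By~\eqref{eq:M} and the union bound, with probability greater than $1-p$ every $G\in\cI$ has a faithful copy.

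The output is a solution for $H$ with probability at least $p$, so there is an outcome in which both events occur. Applying Lemma~\ref{lem:unpump} to a faithful copy of each $G$ shows that the table $\lambda_Y$ of this outcome is good.
\end{proof}

\subsection{The algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
The algorithm is as follows.
\begin{framed}
\begin{enumerate}
\item Without communicating, each vertex finds the lexicographically first good table $\lambda$ for size $n$ by exhaustive search.
\item Compute $\cS(G)$ by Lemma~\ref{lem:strips}, and label the gate of each $S\in\cS(G)$ by $\lambda(S)$. Let $F$ be the union of the gates.
\item Let $G'$ be $G$ with the central layer of every gate deleted. For each component $K$ of $G'$, give $K\setminus F$ the lexicographically first labeling that, together with the labels on $F$, satisfies every vertex of $N^r(K\setminus F)$.
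\end{enumerate}
\end{framed}
We claim that each ball $N^r(v)$ meets $K\setminus F$ for at most one component $K$. Two vertices $u,u'\in N^r(v)\setminus F$ are joined by a path of length at most $2r$, each vertex of which is within distance $r$ of $u$ or of $u'$. By (W1), no such vertex is in the central layer of a gate. So the path lies in $G'$, which proves the claim.

The condition in Step 3 thus involves only labels on $F$ and on $K\setminus F$. Since $\lambda$ is good, the labels on $F$ extend to a solution. This shows that the condition can be met for every $K$, and also that every vertex $v$ with $N^r(v)\subseteq F$ is satisfied. All other vertices are satisfied in Step 3.

By Lemma~\ref{lem:strips}, each $K$ has weak diameter $O(n/w)$, so its vertices can learn all they need for Step 3 in $O(n/w)$ rounds. The total time is $O(n/w)=O(n/\log\log n)$.
\end{proof}

In contrapositive form, the theorem strengthens lower bounds in two ways at once.

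\begin{corollary}\label{cor:global}
If an LCL has no $O(n/\log\log n)$-round $\DetLOCAL$ algorithm, then for every constant $p>0$, solving it with probability $p$ takes $\Omega(n)$ rounds, even with shared randomness, quantum communication, and prior entanglement.
\end{corollary}

\begin{remark}\label{rem:connected}
Some papers, including~\cite{BBOS21}, promise that the input is connected. The deterministic gap is unaffected. Let $\mathcal{A}$ be a $T(n)$-round algorithm for connected inputs. On an arbitrary $n$-vertex input, solve the components of diameter at most $2(T+r+1)$ by gathering them, and run $\mathcal{A}$ on the others. A vertex $v$ in one of the others has some vertex at distance exactly $T+r+2$. The subgraph induced by $N^{T+r+1}(v)$ can therefore be completed to a connected $n$-vertex instance by attaching a path at distance $T+r+1$ from $v$. The outputs of $\mathcal{A}$ on $N^r(v)$ are the same in both instances, so $v$ is satisfied.
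\end{remark}

If the given strategy is only required to work on a restricted class of graphs, then pumping must not leave the class. In Appendix~\ref{app:minor} we show that for minor-closed classes this can be arranged without increasing the number of types beyond $2^{2^{O(w)}}$.

\begin{theorem}\label{thm:minor}
Let $\cG$ be a minor-closed graph class that is closed under disjoint union, such as the planar graphs. Theorem~\ref{thm:gap} remains true when all instances, in both the hypothesis and the conclusion, are restricted to the graphs of $\cG$ of maximum degree at most $\Delta$.
\end{theorem}

\section{Problems at the Edge of the Gap}\label{sect:tight}

We now show that the bound of Theorem~\ref{thm:gap} is attained. In this section $\Delta\ge4$.

\begin{theorem}\label{thm:tight}
There is an LCL $\cQ$ that can be solved in $(1+o(1))\,n/\log\log n$ rounds in $\DetLOCAL$, and for which every strategy with success probability greater than $1/2$ has locality at least $(1-o(1))\,n/\log\log n$, even on planar graphs.
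\end{theorem}

\subsection{The problem}

A \emph{repeat} in a sequence of integers is a run of at least two consecutive positions in which the first and last entries are equal and no entry is larger. It is \emph{minimal} if no shorter run inside it is a repeat. We use the same definitions for cyclic sequences, where the positions of a run must be distinct. The first two parts of the next lemma are standard facts about vertex rankings of paths.

\begin{lemma}\label{lem:repeat}
\begin{enumerate}
\item A sequence of length at least $2^q$ with at most $q$ different values contains a repeat.
\item Let $\nu(j)$ be the exponent of the largest power of 2 dividing $j$. The sequence $\nu(1),\nu(2),\ldots$ contains no repeat.
\item In a linear or cyclic sequence, no step from one position to the next belongs to two different minimal repeats.
\end{enumerate}
\end{lemma}

\begin{proof}
In a sequence without a repeat the maximum occurs once, and the parts on its two sides have fewer values. By induction, the length is at most $2^q-1$. For the second part, between two odd multiples of $2^t$ there is a multiple of $2^{t+1}$.

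For the third part, suppose that two different minimal repeats share a step. Then one of them, say $I'$, starts at a position $i$ that belongs to the other, say $I$, and is not the last position $j$ of $I$. Since $I$ is minimal, $I'$ continues past $j$. The entry at $i$ is a maximum of $I'$ and the entry at $j$ is a maximum of $I$, so the two entries are equal. The run from $i$ to $j$ is then a shorter repeat inside $I'$, a contradiction.
\end{proof}

\paragraph{Inputs.}
Each edge is directed and is either \emph{horizontal} or \emph{vertical}. Each vertex $v$ has two bits, $\val(v)$ and $\msg(v)$. Nothing else is promised about the instance.

Set $\up(v)=u$ if $(v,u)$ is the only vertical edge leaving $v$ and also the only one entering $u$. Define $\lft(v)$ in the same way from the horizontal edges. Both are injective partial maps. A \emph{base} is a vertex that is not in the image of $\up$. The \emph{column} of a base $b$ is the sequence $b_0=b,\ b_1=\up(b_0),\ldots$, continued as long as it is defined. By injectivity, columns are finite and pairwise disjoint. The \emph{height} of a column is its number of vertices, and its \emph{value} is $\sum_i2^i\,\val(b_i)$. If $\lft(b)$ is a base, we call it the \emph{predecessor} of the base $b$. A base without a predecessor is a \emph{source}.

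A vertex $v$ is \emph{crooked} if $u=\lft(v)$ is defined and one of the following holds:
\begin{itemize}
\item exactly one of $\up(v)$ and $\up(u)$ is defined;
\item both are defined, and $\lft(\up(v))$ is undefined or differs from $\up(u)$.
\end{itemize}
Suppose that $b$ has predecessor $b'$ and that its column has no crooked vertex. By induction on $i$, the two columns have the same height and $\lft(b_i)=b'_i$ for all $i$.

\paragraph{Outputs.}
Each vertex outputs four bits $\err$, $\bnd$, $\tie$, $\out$ and a symbol $\cmp\in\{<,=,>\}$. The \emph{bound} of a column is $\sum_i2^i\,\bnd(b_i)$. A base $b$ is \emph{free} if $\err(b)=1$, or if $\tie(b)=1$ and $\cmp(b)$ is ``$=$''. The problem $\cQ$ has the following rules, each of which can be checked within a constant radius.
\begin{framed}
\begin{enumerate}
\item[(R1)] If $\err(v)=1$, then $v$ is crooked, or $\up(v)$ exists and $\err(\up(v))=1$.
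\item[(R2)] If $\up(v)$ exists and $\cmp(\up(v))$ is not ``$=$'', then $\cmp(v)$ equals $\cmp(\up(v))$. Otherwise $\cmp(v)$ is the result of comparing $\val(v)$ with $\bnd(v)$.
\item[(R3)] If $\tie(v)=1$, then $\lft(v)$ exists and $\bnd(v)=\bnd(\lft(v))$; moreover $\tie(\up(v))=1$ if $\up(v)$ exists.
\item[(R4)] If $b$ is a base, then $\cmp(b)$ is not ``$>$''. If also $\tie(b)=0$, then $\cmp(b)$ is ``$=$''.
\item[(R5)] If $b$ is a source, then $\out(b)=\msg(b)$. If $b$ is a base with predecessor $b'$ and $b$ is not free, then $\out(b)=\out(b')$.
\end{enumerate}
\end{framed}
By (R2), the symbol at a base is the result of comparing the value of its column with its bound. Informally, the message of a source must be copied from base to base until the output exhibits a crooked vertex or a repeat among the values.

\subsection{Proof of Theorem~\ref{thm:tight}}

\paragraph{Lower Bound.}
Let $h=\lceil\log(1+\log n)\rceil$ and $L=\lfloor n/h\rfloor$. Take the grid with $L$ columns of height $h$, with vertical edges directed upward and horizontal edges directed from column $j$ to column $j-1$. Pad it with isolated vertices. Give column $j$ the value $\nu(j)$, which is at most $\log n<2^h$.

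Consider any solution. No vertex is crooked, so (R1) forces $\err=0$ everywhere. Suppose that the base of column $j$ is free. Then it has $\tie=1$, and its bound is $\nu(j)$. By (R3) the base of column 1 has $\tie=0$. Let $i<j$ be the largest index whose base has $\tie=0$. By (R3), columns $i,\ldots,j$ all have the same bound. By (R4), this bound equals $\nu(i)$ and is at least the value of each of these columns. So $i,\ldots,j$ is a repeat, contrary to Lemma~\ref{lem:repeat}.

Thus no base of the grid is free, and by (R5) the base of column $L$ outputs the message of the base of column 1. These two vertices are at distance $L-1$. Take two instances that differ only in this message. A strategy of locality less than $L-1$ gives the output of the last base the same distribution in both, so on one of them it succeeds with probability at most $1/2$. Finally, $L-1=(1-o(1))\,n/\log\log n$.

\paragraph{Upper Bound.}
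Let $h_0=\lfloor\log\log n\rfloor-1$. A column is \emph{short} if its height is at most $h_0$, and \emph{tall} otherwise. Short columns have at most $2^{h_0}\le\frac12\log n$ possible values. A \emph{link} is a pair $(b',b)$ such that $b'$ is the predecessor of $b$, and the column of $b$ is short and has no crooked vertex. The links form disjoint directed paths and cycles, and along each of these all columns have the same height. Below, repeats refer to the sequences of values along these paths and cycles.
\begin{framed}
\begin{enumerate}
\item Start with $\err=\tie=\out=0$ and $\bnd=\val$ at every vertex.
\item In each short column that has a crooked vertex, set $\err=1$ from the base up to the lowest such vertex.
\item For each minimal repeat of at most $\sqrt n$ columns, set the bound of each of its columns to the value of its first column. Set $\tie=1$ throughout each of its columns other than the first.
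\item Set $\cmp$ according to (R2) in short columns, and to ``$=$'' elsewhere.
\item Each base $b$ walks along predecessors, beginning at $b$ itself, until it is at a source or at a free base, or has returned to $b$. If it stops at a source $s$, it sets $\out(b)=\msg(s)$.
\end{enumerate}
\end{framed}
By Lemma~\ref{lem:repeat}, different minimal repeats share no link. A column that lies in two of them is therefore an end of both, and both set its bound to its own value. So Step 3 is consistent. The bounds fit into the columns, because all columns of a repeat have the same height. Rule (R1) holds by Step 2. Rule (R2) holds because $\bnd=\val$ outside short columns. A column with $\tie=1$ is linked to its predecessor, has the same bound as its predecessor, and has a value at most that bound. The value of every other column equals its bound. This gives (R3) and (R4). For (R5), the walk from a base that is neither free nor a source has the same result as the walk from its predecessor.

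Steps 1--4 take $O(\sqrt n)$ rounds. It remains to bound the length of a walk in Step 5. Since $\lft$ is injective, the walk visits distinct bases unless it returns to its start. In particular, it visits at most $n/h_0$ tall columns. If it continues from the base of a short column, then that base has $\err=0$, so the walk traverses a link and arrives at another short column. By Lemma~\ref{lem:repeat}, any $\lfloor\sqrt n\rfloor$ consecutive linked columns contain a repeat, and hence a minimal one. The base of its last column is free by Step 3. The walk therefore has length at most $n/h_0+\sqrt n+1=(1+o(1))\,n/\log\log n$. This completes the proof of Theorem~\ref{thm:tight}.\hfill$\square$

\subsection{Further complexities}

Restricting the values that a column may hold gives a hierarchy between $n/\log n$ and the gap.

\begin{theorem}\label{thm:family}
For every integer $k\ge1$ there is an LCL that can be solved in $O(n/\log^{1/k}n)$ rounds in $\DetLOCAL$, and for which every strategy with success probability greater than $1/2$ has locality $\Omega(n/\log^{1/k}n)$.
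\end{theorem}

\begin{proof}
Add to $\cQ$ an output $\cnt(v)\in\{0,\ldots,k+1\}$ and the rule $\cnt(v)\le\val(v)+\cnt(\up(v))$, where the last term is 0 if $\up(v)$ is undefined. Declare a base $b$ to be free also when $\cnt(b)=k+1$. This is possible only if the value of its column has more than $k$ ones in binary.

For the lower bound, let $h=\Theta(\log^{1/k}n)$ be the least integer with $\binom hk\ge1+\log n$. Let $x_0<x_1<\cdots$ be the $h$-bit numbers with exactly $k$ ones. Use the grid of height $h$ with $\lfloor n/h\rfloor$ columns, and give column $j$ the value $x_{\nu(j)}$. These values have no repeat, and no base can have $\cnt=k+1$. As before, no base of the grid is free, and the locality is at least $\lfloor n/h\rfloor-1$.

For the upper bound, run the same algorithm with $h_0=\lfloor(\frac12\log n)^{1/k}\rfloor-1$. Before Step 5, set $\cnt$ as large as the rule allows in short columns, and to 0 elsewhere. The value of a short column whose base is not free has at most $k$ ones. There are at most $(h_0+1)^k\le\frac12\log n$ such values. So any $\lfloor\sqrt n\rfloor$ consecutive linked columns again include a free base, and each walk has length at most $n/h_0+\sqrt n+1$.
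\end{proof}

\appendix

\section{Proof of Theorem~\ref{thm:minor}}\label{app:minor}

We repeat the proof of Theorem~\ref{thm:gap} with $\cI$ restricted to instances in $\cG$. The strategy is applied only to the graph $H$ of Lemma~\ref{lem:table}. Since $\cG$ is closed under disjoint union, it suffices to choose $i$ and $j$ in Lemma~\ref{lem:types} so that $G\in\cG$ implies $G^{(m)}\in\cG$.

A minor-closed class is defined by finitely many excluded minors~\cite{RobertsonS04}, and containing a fixed minor is equivalent to containing a subdivision of one of finitely many graphs. So there is a finite set $\mathcal{J}$ of graphs such that $\cG$ consists of the graphs that contain no subdivision of any $J\in\mathcal{J}$.

A \emph{$J$-marking} of a graph marks some of its vertices with elements of $V(J)\cup E(J)$ and some of its edges with elements of $E(J)$. A vertex is \emph{correct} if one of the following holds:
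\begin{itemize}
\item it is unmarked and has no marked edge;
\item it is marked $e\in E(J)$ and has exactly two marked edges, both marked $e$;
\item it is marked $x\in V(J)$, and the marks on its edges are the edges of $J$ at $x$, each occurring once.
\end{itemize}
Call a marking \emph{complete} if every vertex is correct and every $x\in V(J)$ is used exactly once. In a complete marking, the edges marked $e=xy$ form a path from the vertex marked $x$ to the vertex marked $y$, possibly together with some cycles, and the paths for different $e$ are internally disjoint. Hence a graph has a complete $J$-marking if and only if it contains a subdivision of $J$.

In the notation of Lemma~\ref{lem:types}, let $W_t$ be a small window with $a<t<b$. Consider a $J$-marking of $S[a,t]$ in which all vertices outside $W_a\cup W_t$ are correct and no $x\in V(J)$ is used twice. Its \emph{record} lists the elements of $V(J)$ that are used and, for each vertex of $W_a\cup W_t$, the mark of that vertex and the multiset of marks on its edges in $S[a,t]$. Vertices of $W_t$ are referred to by their names $1,\ldots,|W_t|$. There are $2^{O(w)}$ possible records. Add to the type of $t$ the set of records that occur, for each $J\in\mathcal{J}$. The number of types is still $2^{2^{O(w)}}$, so Lemma~\ref{lem:types} holds with a smaller $\gamma$, and now $S[a,i]$ and $S[a,j]$ have the same records.

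Suppose that a graph contains a copy of $S[a,i]$ as a strip, and that we replace it with $S[a,j]$, identifying $W_j$ with $W_i$. A complete $J$-marking of the new graph induces a marking of $S[a,j]$. Exchange this for a marking of $S[a,i]$ with the same record. The rest of the graph is attached only to the two end windows, so the result is a complete $J$-marking of the old graph. The replacement therefore preserves membership in $\cG$.

Finally, $S[a,j]$ is $S[a,i]$ followed by one copy of $S[i,j]$. Thus $S^{(m)}$ arises from $S[a,b]$ by $2m-1$ such replacements of its initial piece. Doing this for every strip of $\cS(G)$ shows that $G^{(m)}\in\cG$.\hfill$\square$

\end{document}
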